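\documentclass[11pt,oneside]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The bilinear maximal function in the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bilinear Hardy--Littlewood maximal function maps $L^p\times L^q$ into $L^r$ whenever $p,q>1$ and $1/r=1/p+1/q$, in every dimension. This removes the restriction $r>2/3$ from Lacey's theorem, and the range is sharp. The proof gives an endpoint estimate with a logarithmic loss, which extends Bourgain's double recurrence theorem to functions in $L(\log L)^6$. We use multi-frequency projections, approximation by martingales and the Rademacher--Menshov inequality to pass to a thin family of scales. On that family we estimate high moments of the adjoint operator.
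\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to find all Lebesgue exponents for which the bilinear Hardy--Littlewood maximal function is bounded.

Let $d\ge1$ and let $\beta$ be a real $d\times d$ matrix such that both $\beta$ and $\gamma:=\mathrm{Id}-\beta$ are invertible. For measurable functions $f,g$ on $\RR^d$ define
\[
\cM_\beta(f,g)(y):=\sup_{t>0}\frac{1}{|B(0,t)|}\int_{B(0,t)}|f(y+u)\,g(y+\beta u)|\dd u,\qquad y\in\RR^d.
\]
The classical case is $d=1$, $\beta=-1$. Our main result is the following.

\begin{theorem}\label{thm:Lp}
Let $p,q\in[1,\infty]$ and $1/r=1/p+1/q$. There is a constant $C$ such that
\begin{equation}\label{eq:Lp}
\|\cM_\beta(f,g)\|_{L^r(\RR^d)}\le C\|f\|_{L^p(\RR^d)}\|g\|_{L^q(\RR^d)}\qquad\text{for all } f,g
\end{equation}
if and only if $p>1$ and $q>1$.
\end{theorem}

We derive it from an estimate at the endpoint $p=q=1$.

\begin{theorem}\label{thm:end}
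There is a constant $C=C_{d,\beta}$ such that, for every $\Lambda\ge2$ and all integrable functions $a,b\colon\RR^d\to[0,\Lambda]$,
\[
\big|\{y\in\RR^d:\cM_\beta(a,b)(y)>C(\log\Lambda)^5\}\big|\le C\big(\|a\|_{L^1}+\|b\|_{L^1}\big).
\]
\end{theorem}

Theorem~\ref{thm:end} transfers to measure preserving systems. We write $f\in L(\log L)^6$ if $|f|\log^6(2+|f|)$ is integrable.

\begin{theorem}\label{thm:erg}
Let $T$ be an invertible measure preserving transformation of a probability space $(X,\mathcal B,\PP)$, and let $k_1,k_2$ be distinct nonzero integers. If $f,g\in L(\log L)^6$, then the averages
\begin{equation}\label{eq:erg}
\frac1N\sum_{n=1}^N f(T^{k_1n}x)\,g(T^{k_2n}x)
\end{equation}
converge almost everywhere as $N\to\infty$. In particular this holds for $f\in L^p(X)$ and $g\in L^q(X)$ whenever $p,q>1$.
\end{theorem}

We have not tried to optimise the powers of the logarithm. Positivity is essential in the proof, and we make no claim about the bilinear Hilbert transform.

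\subsection{Historical background}
For $r>1$ the inequality \eqref{eq:Lp} follows from H\"older's inequality and the Hardy--Littlewood theorem. Calder\'on conjectured that it also holds for $r=1$. After the work of Lacey and Thiele \cite{LT} on the bilinear Hilbert transform, Lacey \cite{L} proved \eqref{eq:Lp} on the line for $p,q>1$ and $r>2/3$. Demeter, Tao and Thiele \cite{DTT} extended his theorem to multilinear averages. Oscillation and variation estimates were obtained by Demeter \cite{D} and by Do, Oberlin and Palsson \cite{DOP}.

These arguments pass through time-frequency model sums, and for two functions they stop at $r=2/3$. The range $1/2<r\le2/3$ has been a well-known open problem since \cite{L}. To our knowledge, \eqref{eq:Lp} was not known for any exponents in this range.

On the ergodic side, Bourgain \cite{B2} proved that \eqref{eq:erg} converges almost everywhere for bounded $f$ and $g$. Lacey's inequality extends this to $p,q>1$ with $1/p+1/q<3/2$. Assani and Buczolich \cite{AB} showed that convergence can fail for $f,g\in L^1$. So the logarithmic factor in Theorem~\ref{thm:erg} cannot be removed altogether. For other recent directions in the subject see the survey \cite{M}.

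Our argument resembles, and takes its martingale comparison from, S{\l}omian's proof \cite{S} of uniform oscillation estimates for singular Radon operators, which builds on \cite{JSW,MSZ}. There the scales are split into a thin sequence and the gaps between its terms. The multiplier is cut by multi-frequency projections, and a limited number of scales is treated by the Rademacher--Menshov inequality at a logarithmic cost. The remaining scales are treated by comparison with a martingale.

In our problem the relevant frequencies are not rational numbers known in advance. We therefore build the projections from $f$ by an energy increment argument, and the thin sequence becomes a family of stopping cubes. Selecting frequencies from the top scale downwards, and paying a logarithm of their number, goes back to \cite{B2} and \cite{L}.

The step that crosses $r=2/3$ is Proposition~\ref{prop:long}. It has two sources in \cite{B1}. Bourgain expanded a high power of the adjoint of a positive maximal operator and lost only a logarithm of the number of scales. In the appendix on return times, Bourgain, Furstenberg, Katznelson and Ornstein tested a sequence against its own translates.

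In our expansion the arbitrary function $b$ is replaced by a product of translates of $a$, and this product appears with a free translation parameter. Lemma~\ref{lem:trans} shows that the maximal function is well behaved for all but an exponentially small proportion of the translations. The paper does not rely on Lacey's theorem.

\section{Preliminaries}

\subsection{Basic notation}
Unless stated otherwise, the constants $C,c>0$ and those implicit in $\lesssim$ depend only on $d$ and $\beta$. We put $e(t):=e^{2\pi it}$ and $\av{\varphi}{W}:=|W|^{-1}\int_W\varphi$. Cubes are half-open with sides parallel to the axes, and $sI$ is the concentric dilate of a cube $I$ by a scalar $s$. For the matrices $\beta,\gamma$, the sets $\beta I,\gamma I$ are the linear images of $I$.

\subsection{Dyadic cubes and martingales}
Fix a dyadic grid, an integer $N\ge1$, and finitely many cubes of the grid of side $2^N$. Let $\cD$ consist of these cubes and their dyadic subcubes of side at least $2^{-N}$. The cubes of side $2^{-N}$ are called \emph{minimal}. No constant below depends on $\cD$. For $I\in\cD$ and $\cS\subseteq\cD$ put
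\[
A_I(f,g)(y):=\av{f(\cdot)\,g(\gamma y+\beta\,\cdot)}{I},\qquad
M_\cS(f,g)(y):=\max_{y\in I\in\cS}|A_I(f,g)(y)|,\qquad
\|\cS\|:=\sum_{I\in\cS}|I|.
\]
An empty maximum is zero.

We use two geometric facts. First, there is a constant $D\ge1$ such that $\gamma y+\beta I\subseteq DI$ for $y\in I$. Second, let $J$ be a cube of side $2^k$. Since $\gamma+\beta=\mathrm{Id}$, the sets
\begin{equation}\label{eq:sets}
\gamma I+\beta I+J,\qquad I\in\cD,\quad\side(I)=2^k,
\end{equation}
have bounded overlap. If $\side(I_0)\ge2^k$, then $O(|I_0|/|J|)$ of them meet $\beta I_0$.

The first \emph{generation} of a family $\cS$ consists of its maximal cubes. The $(j+1)$-th generation consists of the maximal cubes of $\cS$ strictly contained in a cube of the $j$-th. If we add to the $j$-th generation the minimal cubes that it does not cover, we get a partition $\cP_j$, and $\cP_{j+1}$ refines $\cP_j$.

The next lemma compares moving averages with the dyadic martingale. It is a variant of the square function estimate in \cite{JSW}.

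\begin{lemma}\label{lem:mart}
Let $\osc_I(\varphi):=\sup_{y\in I}|\av{\varphi}{\gamma y+\beta I}-\av{\varphi}{I}|$. Then
\[
\sum_{I\in\cD}|I|\osc_I(\varphi)^2\lesssim\|\varphi\|_2^2 .
\]
\end{lemma}

\begin{proof}
Write $\varphi=\sum_j\varphi_j$, where the martingale difference $\varphi_j$ is constant on grid cubes of side $2^j$ and has mean zero on those of side $2^{j+1}$. Let $\side(I)=2^k$ and $W=\gamma y+\beta I$.

If $j<k$, then $\av{\varphi_j}{I}=0$, and only the cubes of side $2^{j+1}$ that meet $\partial W$ contribute to $\av{\varphi_j}{W}$. They have total measure $O(2^{j-k}|I|)$. Hence $|I|\osc_I(\varphi_j)^2\lesssim2^{j-k}\int_{DI}|\varphi_j|^2$.

If $j\ge k$, then $\osc_I(\varphi_j)\le2\sup_{DI}|\varphi_j|$, and it vanishes unless $DI$ meets the boundary of a grid cube of side $2^j$. Each such boundary meets $DI$ for $O(2^{(j-k)(d-1)})$ cubes $I$.

In both cases $\sum_{\side(I)=2^k}|I|\osc_I(\varphi_j)^2\lesssim2^{-|j-k|}\|\varphi_j\|_2^2$. Sum over $k$ with $j-k$ fixed, and then apply Minkowski's inequality in $j-k$.
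\end{proof}

We also need the Rademacher--Menshov inequality, which follows from the binary expansion of $j$:
\begin{equation}\label{eq:RM}
\max_{0\le j\le2^m}|\xi_j|\le|\xi_0|+\sum_{i=0}^m\Big(\sum_{0\le j<2^{m-i}}|\xi_{(j+1)2^i}-\xi_{j2^i}|^2\Big)^{1/2}.
\end{equation}

\subsection{An exponential estimate for translations}
In the bilinear problem the averaging cube and the argument of $g$ depend on the same point $y$. In the hypothesis of the next lemma they vary independently.

\begin{lemma}\label{lem:trans}
Let $I_0\in\cD$ have side $2^{k_0}$. Let $Y_I\colon\RR^d\to[0,\infty)$ be measurable functions indexed by the cubes $I\in\cD$ of side at most $2^{k_0}$. Put
\[
Y_I^*(x,w):=\max_{x\in I'\subseteq I}Y_{I'}(w)\quad(x\in I),\qquad
Z(t):=\int\max_{I\ni y}Y_I(\gamma y+t)\dd y .
\]
Suppose that $\rho>0$ and that for all $k\le k_0$ and all cubes $J$ of side $2^k$,
\begin{equation}\label{eq:hyp}
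\sum_{\side(I)=2^k}\int_{\gamma I+J}\av{Y_I^*(\cdot,w)}{I}\dd w\le\rho .
\end{equation}
Then for every $H\ge0$,
\[
\int_{I_0}\big(Z(-\gamma y)-H\rho\big)_+\dd y\lesssim\rho\,e^{-cH}|I_0| .
\]
\end{lemma}

\begin{proof}
Let $\delta_I(w):=\big(Y_I(w)-\max_{I'\supsetneq I}Y_{I'}(w)\big)_+$ be the increment of the running maximum. Then
\[
\max_{I\ni y}Y_I(w)=\sum_{I\ni y}\delta_I(w),\qquad\sum_{x\in I'\subseteq I}\delta_{I'}(w)\le Y_I^*(x,w).
\]
Let $J_k(t)$ be the standard dyadic cube of side $2^k$ containing $t$. The substitution $w=\gamma y+t$ gives
\[
Z(t)\lesssim\sum_{k\le k_0}z_k(t),\qquad z_k(t):=\sum_{\side(I)=2^k}\int_{\gamma I+J_k(t)}\delta_I(w)\dd w .
\]
The function $z_k$ is constant on standard dyadic cubes of side $2^k$. Let $J$ be such a cube, and let $I'\subseteq I$ have sides $2^{k'}\le2^k$. For fixed $w$, the set of $t\in J$ with $w\in\gamma I'+J_{k'}(t)$ has measure $O(|I'|)$. It is empty unless $w\in\gamma I+J$. Therefore
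\[
\Big\langle\sum_{k'\le k}z_{k'}\Big\rangle_J\lesssim\sum_{\side(I)=2^k}\int_{\gamma I+J}\sum_{I'\subseteq I}\frac{|I'|}{|I|}\delta_{I'}(w)\dd w\le\rho .
\]

We finish with the usual proof of the energy inequality for increasing processes \cite{G}. We have
\[
\Big(\sum_kz_k\Big)^m\le m!\sum_{k_1\ge\dots\ge k_m}z_{k_1}\cdots z_{k_m}.
\]
Integrate out the factors one at a time, starting from the smallest scale. This gives $\av{Z^m}{J}\le m!(C\rho)^m$ for each standard dyadic cube $J$ of side $2^{k_0}$, and so $\av{\exp(Z/(2C\rho))}{J}\le2$. The set $-\gamma I_0$ is covered by $O(1)$ such cubes, and the lemma follows.
\end{proof}

\subsection{Linearisation}\label{sec:lin}
Let $\mu>0$ and $K\ge2$, and let $\cS\subseteq\cD$ satisfy $\|\cS\|\le K\mu$. By Chebyshev's inequality the set
\[
\Omega:=\Big\{y:\sum_{I\in\cS}\one_{3DI}(y)>K^2\Big\}
\]
has measure $O(\mu/K)$. Suppose that $E$ is disjoint from $\Omega$, and that for each $y\in E$ we have measurably chosen a cube $I(y)\in\cS$ containing $y$. Let $\cS_E$ be the family of chosen cubes. If $|I'|\ge|I|$ and $DI'$ meets $DI$, then $I\subseteq3DI'$. Hence
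\begin{equation}\label{eq:count}
\#\{I'\in\cS:|I'|\ge|I|,\ DI'\cap DI\ne\emptyset\}\le K^2\qquad\text{for every }I\in\cS_E .
\end{equation}
In particular $\cS_E$ has at most $K^2$ generations.

Given functions $a_I$ supported in $I$, define for $y\in E$ and $I=I(y)$ the kernel
\[
\kappa_y(z):=|\det\beta|^{-1}|I|^{-1}a_I\big(\beta^{-1}(z-\gamma y)\big).
\]
It is supported in $DI$, and for every function $G$ and every $t\in\RR^d$,
\begin{equation}\label{eq:kernel}
\int\kappa_y(z)G(z+t)\dd z=\av{a_I(\cdot)\,G(\gamma y+t+\beta\,\cdot)}{I}.
\end{equation}

\section{Proof of Theorem~\ref{thm:end}}

There are $3^d$ dyadic grids such that every ball lies in a cube of comparable size from one of them. Also $y+\beta u=\gamma y+\beta(y+u)$. By monotone convergence it is therefore enough to prove Theorem~\ref{thm:end} for $M_\cD$ in place of $\cM_\beta$.

We split the problem into long scales, given by a family $\cS$ of controlled total volume, and the short scales between them.

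\begin{proposition}[Long scales]\label{prop:long}
There is a constant $K_0$ with the following property. Let $K\ge K_0$, and let $a,b\colon\RR^d\to[0,K]$ have integrals at most $\mu$. If $\|\cS\|\le K\mu$, then
\[
\big|\{M_\cS(a,b)>C(\log K)^5\}\big|\lesssim\mu .
\]
\end{proposition}

\begin{proposition}[Short scales]\label{prop:short}
Let $f,g\colon\RR^d\to[0,1]$ have integrals at most $\mu$, and let $0<\varepsilon\le1/2$. There is a family $\cS\subseteq\cD$ with $\|\cS\|\lesssim\varepsilon^{-64}\mu$ such that
\[
\big|\{M_\cD(f,g)>M_\cS(f,g)+\varepsilon\}\big|\lesssim\mu .
\]
\end{proposition}

Let $\mu=\|a\|_1+\|b\|_1$, which we may assume positive. Apply Proposition~\ref{prop:short} with $f=a/\Lambda$, $g=b/\Lambda$ and $\varepsilon=\Lambda^{-2}$. It gives $M_\cD(a,b)\le M_\cS(a,b)+1$ outside a set of measure $O(\mu)$. Proposition~\ref{prop:long} with $K=C\Lambda^{128}$ then yields Theorem~\ref{thm:end}. It remains to prove the two propositions.

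\subsection{Estimates for long scales}
Call $I\in\cD$ \emph{good} if $\av{a}{I'}\le1$ for every $I'\in\cD$ containing $I$. The cubes with $\av{a}{I'}>1$ cover a set of measure at most $\mu$. Remove this set and the set $\Omega$ of Section~\ref{sec:lin} from $\{M_\cS(a,b)>\alpha\}$, and call the result $E$. We show that $|E|<\mu$ if $\alpha=C(\log K)^5$ with $C$ large.

For $y\in E$ choose $I(y)\in\cS$ with $A_{I(y)}(a,b)(y)>\alpha$. This cube is good. Form the kernels $\kappa_y$ from $a_I=a\one_I$, and let $U:=\int_E\kappa_y\dd y$. Then $U\ge0$ and
\begin{equation}\label{eq:dual}
\alpha|E|\le\int Ub,\qquad\int U\le|E| .
\end{equation}
We claim that for every integer $m\ge2$,
\begin{equation}\label{eq:rec}
\int U^m\lesssim m^3(\log K)^2\int U^{m-1}+\mu ,
\end{equation}
with a constant independent of $m$.

\subsubsection{Expansion of the moments}
By symmetry,
\begin{equation}\label{eq:expand}
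\int U^m\le m\int_{E^{m-1}}\bigg(\int_{\substack{y_1\in E\\|I(y_1)|\le\min_{i\ge2}|I(y_i)|}}\int\prod_{i=1}^m\kappa_{y_i}(z)\dd z\dd y_1\bigg)\dd y_2\cdots\dd y_m .
\end{equation}
Fix $y_2,\dots,y_m$, put $I_i=I(y_i)$, and relabel so that $I_2$ is a smallest of these cubes. With $v_i:=y_i-y_2$ we have
\[
\prod_{i=2}^m\kappa_{y_i}(z)=G(z-\gamma y_2)\prod_{i=2}^m|I_i|^{-1},\qquad
G(z):=\prod_{i=2}^m|\det\beta|^{-1}(a\one_{I_i})\big(\beta^{-1}(z-\gamma v_i)\big).
\]
The function $G$ depends on the cubes $I_i$ and the differences $v_i$, but not otherwise on $y_2$. It is supported in $\beta I_2$, and $0\le G\le K^{2m-2}$ if $K_0$ is large. The product vanishes unless, for each $i\ge3$,
\begin{equation}\label{eq:constraints}
DI_i\cap DI_2\ne\emptyset\qquad\text{and}\qquad\gamma v_i\in\beta I_2-\beta I_i .
\end{equation}
The second condition confines $v_i$ to a set of measure $O(|I_i|)$, which is at most $K|I_i|$ if $K_0$ is large.

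For $|I|\le|I_2|$ let $Y_I(w):=\av{a(\cdot)G(w+\beta\,\cdot)}{I}$ if $I$ is good, and $Y_I:=0$ otherwise. Let $Z$ be as in Lemma~\ref{lem:trans}, with $I_0=I_2$. By \eqref{eq:kernel}, the expression in parentheses in \eqref{eq:expand} is at most
\begin{equation}\label{eq:Zbound}
Z(-\gamma y_2)\prod_{i=2}^m|I_i|^{-1}.
\end{equation}

\subsubsection{The translation estimate}
We verify \eqref{eq:hyp}. If $I$ is not good, none of its subcubes is, and $Y_I^*=0$. If $I$ is good, then $Y_I^*(\cdot,w)$ is at most the dyadic maximal function on $I$ of
\[
\varphi_w:=a(\cdot)G(w+\beta\,\cdot)\le K^{2m}.
\]
Integrating the weak type $(1,1)$ inequality over the levels between $K^{-4m}$ and $K^{2m}$, we obtain
\[
\av{Y_I^*(\cdot,w)}{I}\le6m(\log K)\av{\varphi_w}{I}+K^{-4m}.
\]
Since $\av{a}{I}\le1$,
\[
\int_{\gamma I+J}\av{\varphi_w}{I}\dd w\le\int_{\gamma I+\beta I+J}G .
\]
Only the cubes $I$ for which $\gamma I+\beta I+J$ meets $\beta I_2$ contribute to \eqref{eq:hyp}. By the properties of the sets \eqref{eq:sets}, the hypothesis \eqref{eq:hyp} holds with
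\[
\rho=Cm(\log K)\int G+CK^{-4m}|I_2| .
\]

Take $H=7c^{-1}m\log K$, with $c$ from Lemma~\ref{lem:trans}. In \eqref{eq:Zbound} use
\[
Z\le CHm(\log K)\int G+\Big(CHK^{-4m}|I_2|+(Z-H\rho)_+\Big).
\]
We have $\prod_{i\ge2}|I_i|^{-1}\int G=\int\prod_{i\ge2}\kappa_{y_i}$. So the first term contributes $O(m^3(\log K)^2)\int U^{m-1}$ to \eqref{eq:expand}.

For the second term, the relabelling costs a further factor $m-1$. Fix the cubes $I_2,\dots,I_m$ and the differences $v_i$, and integrate over all $y_2\in I_2$. By Lemma~\ref{lem:trans} and $\int G\lesssim K^{2m}|I_2|$, the result is at most a constant times
\[
\big(HK^{-4m}|I_2|+\rho K^{-7m}\big)|I_2|\lesssim m(\log K)K^{-4m}|I_2|^2 .
\]
Now integrate over the $v_i$ and sum over the cubes, using \eqref{eq:constraints} and \eqref{eq:count}. The second term contributes to \eqref{eq:expand} at most a constant times
\[
m^3(\log K)\,K^{-4m}\cdot K^{m-2}\cdot K^{2(m-2)}\sum_{I_2\in\cS}|I_2|\lesssim\mu .
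\]
This proves \eqref{eq:rec}.

\subsubsection{Conclusion}
Suppose that $|E|\ge\mu$, and let $s=\lceil\log K\rceil\ge2$. From \eqref{eq:dual} and \eqref{eq:rec} we get by induction
\[
\int U^s\le\big(C(\log K)^5\big)^{s-1}|E| .
\]
Also $\|b\|_{s'}\le K^{1/s}\mu^{1/s'}\le e|E|^{1/s'}$. H\"older's inequality in \eqref{eq:dual} now gives $\alpha\lesssim(\log K)^5$. So $|E|<\mu$ when $\alpha$ is a large multiple of $(\log K)^5$. Proposition~\ref{prop:long} is proved.

\subsection{Estimates for short scales}
Let $f,g$ be as in Proposition~\ref{prop:short}. Until Section~\ref{sec:sum} we fix a parameter $0<\lambda\le1/2$.

\subsubsection{Multi-frequency projections}
We work in $L^2(\RR^d;\ell^2)$, where $\ell^2$ has orthonormal basis $\be_0,\be_1,\dots$, and we identify $f$ with $f\be_0$. We shall select finitely many pairs $(I_\nu,\theta_\nu)\in\cD\times\RR^d$, $\nu=1,2,\dots$. To each pair we attach the function
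\[
\psi_\nu(x):=e(\theta_\nu\cdot x)\be_0+\be_\nu .
\]
The extra coordinate keeps the coefficients below bounded even when two frequencies are close.

For $I\in\cD$ let $\cA_I:=\{\nu:I_\nu\supseteq I\}$, and let $P_I$ be the orthogonal projection onto the span of $\{\one_I\psi_\nu:\nu\in\cA_I\}$. Write
\[
P_If=\one_I\sum_{\nu\in\cA_I}c_{I,\nu}\psi_\nu,\qquad
s_I(x):=\one_I(x)\sum_{\nu\in\cA_I}c_{I,\nu}e(\theta_\nu\cdot x),\qquad
r_I:=\one_If-s_I .
\]
Put $c_{I,\nu}=0$ for $\nu\notin\cA_I$, and $c_I=(c_{I,\nu})_{\nu\ge1}$. The function $r_I$ is the $\be_0$-coordinate of $\one_If-P_If$. The vector $c_I$ consists of the other coordinates of $P_If$ on $I$. Hence
\begin{equation}\label{eq:bounds}
\av{|r_I|^2}{I}\le1,\qquad\|c_I\|_{\ell^2}\le1 .
\end{equation}
For a partition $\cP$ into cubes of $\cD$, let $P_\cP:=\sum_{I\in\cP}P_I$. This is an orthogonal projection, and its range increases when $\cP$ is refined.

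To select the pairs, go through the cubes of $\cD$ in order of decreasing size. At the cube $I$, as long as there is $\theta$ with $|\av{r_I(\cdot)e(-\theta\cdot{})}{I}|>\lambda$, add the pair $(I,\theta)$ with a new index $\nu$ and recompute $P_I$.

Just before such a step, $\one_If-P_If$ has no $\be_\nu$-coordinate. Its inner product with $\one_I\psi_\nu$ therefore has modulus greater than $\lambda|I|$, so the step increases $\|P_If\|_2^2$ by at least $\lambda^2|I|/2$. Passing from a cube to its children does not decrease the total energy, which is at most $\|f\|_2^2\le\mu$. Thus the process stops, and
\begin{equation}\label{eq:greedy}
\sum_\nu|I_\nu|\le2\lambda^{-2}\mu,\qquad
\sup_{\theta\in\RR^d}\Big|\frac1{|I|}\int_Ir_I(x)e(-\theta\cdot x)\dd x\Big|\le\lambda\quad\text{for all }I\in\cD .
\end{equation}
By Plancherel's theorem, the second bound implies
\begin{equation}\label{eq:single}
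\int\big|\av{r_I(\cdot)G(w+\beta\,\cdot)}{I}\big|^2\dd w\le\lambda^2\|G\|_2^2,\qquad G\in L^2(\RR^d).
\end{equation}
We decompose
\[
A_I(f,g)=S_I+R_I,\qquad S_I:=A_I(s_I,g),\qquad R_I:=A_I(r_I,g).
\]

\subsubsection{Approximation by martingales}
The term $S_I$ is almost constant between stopping cubes.

\begin{lemma}\label{lem:stable}
There are a family $\cS_\lambda\subseteq\cD$ with $\|\cS_\lambda\|\lesssim\lambda^{-8}\mu$ and a set $\Omega_\lambda$ with $|\Omega_\lambda|\lesssim\lambda\mu$ such that the following hold.
\begin{enumerate}
\item If no cube of $\cS_\lambda$ contains $I$, then $S_I=0$.
\item If $I\subseteq I'$ and no $I''\in\cS_\lambda$ satisfies $I\subseteq I''\subsetneq I'$, then $|S_I-S_{I'}|\le6\lambda$ on $I\setminus\Omega_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_\lambda:=\{\sum_\nu\one_{I_\nu}>\lambda^{-3}\}$. It has measure at most $2\lambda\mu$ by \eqref{eq:greedy}. Put $\tau:=\lambda^3$ and $g_\nu(z):=e(\theta_\nu\cdot\beta^{-1}z)g(z)$. A change of variables gives
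\begin{equation}\label{eq:S}
S_I(y)=\sum_{\nu\in\cA_I}c_{I,\nu}\,e(-\theta_\nu\cdot\beta^{-1}\gamma y)\,\av{g_\nu}{\gamma y+\beta I}.
\end{equation}

Given vectors $u_I$, define their \emph{jump cubes} from the top down, as follows. Select $I$ if $|u_I-u_{I'}|>\tau$, where $I'$ is the smallest selected cube strictly containing $I$. If there is no such cube, read $u_{I'}$ as $0$. Let $\cS_\lambda$ consist of:
\begin{enumerate}
\item[(a)] the cubes $I_\nu$;
\item[(b)] the jump cubes of $(c_I)_{I\in\cD}$;
\item[(c)] for each $\nu$, the jump cubes of $(\av{g_\nu}{I})_{I\subseteq I_\nu}$;
\item[(d)] for each $\nu$, the cubes $I\subseteq I_\nu$ with $\osc_I(g_\nu)>\tau$, together with their children in $\cD$.
\end{enumerate}

Let $\cP_1,\cP_2,\dots$ be the partitions given by the generations of the family (b), and put $P_{\cP_0}:=0$. On a cube of the $(j+1)$-th generation we have $|P_{\cP_{j+1}}f-P_{\cP_j}f|>\tau$. These differences are orthogonal, so the family (b) has total volume at most $\tau^{-2}\mu$.

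The same argument with conditional expectations bounds the volume in (c) by $\tau^{-2}|I_\nu|$ for each $\nu$. Lemma~\ref{lem:mart}, applied to $g_\nu\one_{DI_\nu}$, bounds the volume in (d) by $O(\tau^{-2}|I_\nu|)$ for each $\nu$. With \eqref{eq:greedy} this gives $\|\cS_\lambda\|\lesssim\lambda^{-8}\mu$.

Assertion (1) follows from (a). In (2) we may assume $I\ne I'$. Then $\cA_I=\cA_{I'}$ by (a), and $\|c_I-c_{I'}\|_{\ell^2}\le2\tau$ by (b). For $\nu\in\cA_I$, (c) gives $|\av{g_\nu}{I}-\av{g_\nu}{I'}|\le2\tau$. By (d), both $\osc_I(g_\nu)$ and $\osc_{I'}(g_\nu)$ are at most $\tau$. So for $y\in I$ the moving averages in \eqref{eq:S} for $I$ and $I'$ differ by at most $4\tau$.

If $y\notin\Omega_\lambda$, then $\#\cA_I\le\lambda^{-3}$. By \eqref{eq:bounds} and the Cauchy--Schwarz inequality,
\[
|S_I(y)-S_{I'}(y)|\le\lambda^{-3/2}(2\tau+4\tau)\le6\lambda .\qedhere
\]
\end{proof}

\subsubsection{Estimates for the remainder}
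On a thin family of cubes the term $R_I$ gains a power of $\lambda$.

\begin{lemma}\label{lem:rem}
If $K\ge2$ and $\|\cS\|\le K\mu$, then for every $\alpha>0$,
\[
\Big|\Big\{y:\max_{y\in I\in\cS}|R_I(y)|>\alpha\Big\}\Big|\lesssim\alpha^{-2}\lambda^{1/2}(\log K)^2\mu+\mu/K .
\]
\end{lemma}

\begin{proof}
Let $E$ be the set on the left with $\Omega$ removed. For $y\in E$ choose $I(y)\in\cS$ and $|h(y)|=1$ such that $h(y)R_{I(y)}(y)>\alpha$. For $G\in L^2(\RR^d)$ put
\[
Y_I(w):=\big|\av{r_I(\cdot)G(w+\beta\,\cdot)}{I}\big|\ \text{ if }I\in\cS_E,\qquad Y_I:=0\ \text{ otherwise.}
\]

\emph{Step 1.} We show that for every $I\in\cD$ and every measurable set $W$,
\begin{equation}\label{eq:local}
\int_W\av{Y_I^*(\cdot,w)^2}{I}\dd w\lesssim\lambda(\log K)^2\int_{W+\beta I}|G|^2 .
\end{equation}
Only the values of $G$ on $W+\beta I$ matter, so it suffices to treat $W=\RR^d$.

Let $\cP_0=\{I\}$. Let $\cP_1,\cP_2,\dots$ be the partitions of $I$ given by the generations of the cubes of $\cS_E$ strictly inside $I$. Define
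\[
\xi_j(x,w):=\av{r_{I'}(\cdot)G(w+\beta\,\cdot)}{I'}\qquad\text{for }x\in I'\in\cP_j .
\]
Then $Y_I^*\le\max_{j\le K^2}|\xi_j|$. In this step $\|\cdot\|$ and $(\cdot,\cdot)$ refer to the measure $|I|^{-1}\dd x\dd w$ on $I\times\RR^d$. By \eqref{eq:single}, $\|\xi_j\|\le\lambda\|G\|_2$. In view of \eqref{eq:RM}, it is enough to prove
\begin{equation}\label{eq:square}
\sum_{j<n}\|\xi_{j+1}-\xi_j\|^2\le3\lambda\|G\|_2^2
\end{equation}
for an arbitrary refining sequence $\cP_0,\dots,\cP_n$ of partitions of $I$.

Let $\EE_j$ be the conditional expectation in $x$ with respect to $\cP_j$. Put $\Delta_j:=P_{\cP_{j+1}}-P_{\cP_j}$ and $\Gamma_w(x):=\one_I(x)\overline{G(w+\beta x)}\,\be_0$. With $[\cdot,\cdot]$ the inner product of $\ell^2$, we have $\xi_j=\EE_j[f-P_{\cP_j}f,\Gamma_w]$.

The $\Delta_j$ are orthogonal projections with mutually orthogonal ranges. Moreover $\Delta_j$ commutes with multiplication by $\one_{I'}$ for $I'\in\cP_j$. Hence
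\[
\EE_j\xi_{j+1}-\xi_j=-\EE_j[\Delta_jf,\Gamma_w]=-\EE_j[\Delta_jf,\Delta_j\Gamma_w].
\]
For each fixed $x$, the Cauchy--Schwarz inequality and \eqref{eq:single} give
\[
\int|\xi_j|\,|\EE_j\xi_{j+1}-\xi_j|\dd w\le\lambda\|G\|_2\,\big(\EE_j|\Delta_jf|^2\big)^{1/2}\Big(\int\EE_j|\Delta_j\Gamma_w|^2\dd w\Big)^{1/2}.
\]
By Bessel's inequality,
\[
\sum_j\av{|\Delta_jf|^2}{I}\le1,\qquad\sum_j\int\av{|\Delta_j\Gamma_w|^2}{I}\dd w\le\|G\|_2^2 .
\]
Since $\xi_j$ is constant in $x$ on the cubes of $\cP_j$, another application of the Cauchy--Schwarz inequality yields
\[
\sum_j|(\xi_{j+1}-\xi_j,\xi_j)|\le\lambda\|G\|_2^2 .
\]
Now \eqref{eq:square} follows by summing the identity
\[
\|\xi_{j+1}-\xi_j\|^2=\|\xi_{j+1}\|^2-\|\xi_j\|^2-2\operatorname{Re}(\xi_{j+1}-\xi_j,\xi_j).
\]

\emph{Step 2.} Form the kernels $\kappa_y$ from $a_I=r_I$, and let $U:=\int_Eh(y)\kappa_y\dd y$. Then
\[
\alpha|E|\le\|g\|_2\|U\|_2\le\mu^{1/2}\|U\|_2 .
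\]
For $I_0\in\cS_E$ take $G(z):=|\det\beta|^{-1}\overline{r_{I_0}(\beta^{-1}z)}$. This function is supported in $\beta I_0$, and $\|G\|_2^2\lesssim|I_0|$ by \eqref{eq:bounds}. Let $Z_{I_0}$ be the function of Lemma~\ref{lem:trans} for the corresponding $Y_I$, $|I|\le|I_0|$.

Expand $\|U\|_2^2$ and order the two cubes by size. By \eqref{eq:kernel},
\[
\|U\|_2^2\le2\sum_{I_0\in\cS_E}\frac1{|I_0|}\int_{\{y\in E:\,I(y)=I_0\}}Z_{I_0}(-\gamma y)\dd y .
\]
By \eqref{eq:local}, the term of \eqref{eq:hyp} indexed by $I$ is at most a constant times
\[
\lambda^{1/2}(\log K)\,|I|^{1/2}\Big(\int_{\gamma I+\beta I+J}|G|^2\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality and the properties of the sets \eqref{eq:sets} show that \eqref{eq:hyp} holds with $\rho=C\lambda^{1/2}(\log K)|I_0|$. Lemma~\ref{lem:trans} with $H=2c^{-1}\log K$ gives
\[
\|U\|_2^2\lesssim\lambda^{1/2}(\log K)\big(H|E|+K^{-2}\|\cS\|\big)\lesssim\lambda^{1/2}(\log K)^2\big(|E|+\mu/K\big).
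\]
Thus either $|E|\le\mu/K$ or $\alpha^2|E|\lesssim\lambda^{1/2}(\log K)^2\mu$. Since $|\Omega|\lesssim\mu/K$, the lemma follows.
\end{proof}

\subsubsection{Summation over the levels}\label{sec:sum}
Carry out the construction for each $\lambda=2^{-\ell}$, $\ell\ge1$. Denote the resulting objects by $S_I^\ell$, $R_I^\ell$, $\cS^\ell$ and $\Omega^\ell$. By \eqref{eq:single}, $\|R_I^\ell\|_2\lesssim2^{-\ell}\|g\|_2$. So for every $\ell_0\ge1$ and $I\in\cD$, almost everywhere,
\begin{equation}\label{eq:tele}
A_I(f,g)=S_I^{\ell_0}+\sum_{\ell\ge\ell_0}\big(S_I^{\ell+1}-S_I^\ell\big).
\end{equation}

Apply Lemma~\ref{lem:rem} at level $\ell$ to the family $\cS^1\cup\dots\cup\cS^{\ell+1}$, with $K=C2^{8\ell}$ and $\alpha=2^{-\ell/8}$. Outside a set of measure $O(\ell^22^{-\ell/4}\mu)$ we obtain
\begin{equation}\label{eq:Rsmall}
|R_{I'}^\ell(y)|\le2^{-\ell/8}\qquad\text{whenever }y\in I'\in\cS^1\cup\dots\cup\cS^{\ell+1}.
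\end{equation}
These exceptional sets and the sets $\Omega^\ell$ have total measure $O(\mu)$. Fix $y$ outside all of them, and a cube $I\ni y$.

Let $I'$ be the smallest cube of $\cS^\ell\cup\cS^{\ell+1}$ containing $I$. If there is none, then $S_I^\ell=S_I^{\ell+1}=0$. Otherwise Lemma~\ref{lem:stable} and \eqref{eq:Rsmall} give
\[
|S_I^{\ell+1}(y)-S_I^\ell(y)|\le12\cdot2^{-\ell}+|R_{I'}^\ell(y)-R_{I'}^{\ell+1}(y)|\lesssim2^{-\ell/8}.
\]
In the same way, using the smallest cube of $\cS^{\ell_0}$ containing $I$,
\[
|S_I^{\ell_0}(y)|\le M_{\cS^{\ell_0}}(f,g)(y)+C2^{-\ell_0/8}.
\]
By \eqref{eq:tele}, $M_\cD(f,g)\le M_{\cS^{\ell_0}}(f,g)+C2^{-\ell_0/8}$ outside a set of measure $O(\mu)$. Let $\ell_0\ge1$ be the least integer with $C2^{-\ell_0/8}\le\varepsilon$. Then $\|\cS^{\ell_0}\|\lesssim2^{8\ell_0}\mu\lesssim\varepsilon^{-64}\mu$. This proves Proposition~\ref{prop:short}, and with it Theorem~\ref{thm:end}.

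\section{Proofs of Theorems~\ref{thm:Lp} and \ref{thm:erg}}

\subsection{The $L^p$ inequalities}
In this subsection constants may also depend on $p$ and $q$. If one exponent is $\infty$ and the other exceeds $1$, then \eqref{eq:Lp} is the Hardy--Littlewood theorem. So let $1<p,q<\infty$. We prove that for sets $F,G$ of finite positive measure and $\alpha>0$,
\begin{equation}\label{eq:rwt}
\big|\{\cM_\beta(\one_F,\one_G)>C\alpha\}\big|\lesssim\mu:=\alpha^{-r}|F|^{r/p}|G|^{r/q}.
\end{equation}
Put $\varepsilon=|F|/\mu$ and $\delta=|G|/\mu$, so that $\alpha=\varepsilon^{1/p}\delta^{1/q}$.

Suppose that $\varepsilon,\delta\le1/2$. Apply Theorem~\ref{thm:end} to $a=\one_F/\varepsilon$ and $b=\one_G/\delta$, with $\Lambda=(\varepsilon\delta)^{-1}$. Outside a set of measure $O(\mu)$ it gives
\[
\cM_\beta(\one_F,\one_G)\lesssim\varepsilon\delta\log^5\frac1{\varepsilon\delta}\lesssim\varepsilon^{1/p}\delta^{1/q}=\alpha .
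\]
If $\varepsilon>1/2$, then $\alpha\ge\delta^{1/q}/2$. Bound $\one_F$ by $1$ and use the Hardy--Littlewood theorem on $L^q$. The set in \eqref{eq:rwt} then has measure $O(\alpha^{-q}|G|)=O(\mu)$. The case $\delta>1/2$ is symmetric. This proves \eqref{eq:rwt}.

We now use the multilinear Marcinkiewicz theorem \cite{GLLZ}. Suppose that an operator, sublinear in each of its two arguments, is of restricted weak type $(p_j,q_j,r_j)$ at three non-collinear points $(1/p_j,1/q_j)$, where $1/r_j=1/p_j+1/q_j$. The theorem states that it is then of strong type in the interior of the triangle with these vertices. Since \eqref{eq:rwt} holds throughout the open unit square, \eqref{eq:Lp} follows.

For the converse let $p=1$. Take $f=\one_{B(0,1)}$ and $g(x)=(1+|x|)^{-d/q}\one_{B(0,R)}(x)$. Considering $u\in B(-y,1)$, we see that
\[
\cM_\beta(f,g)(y)\gtrsim|y|^{-d-d/q}=|y|^{-d/r}\qquad\text{for }C\le|y|\le R/C .
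\]
Thus $\|\cM_\beta(f,g)\|_r\gtrsim(\log R)^{1+1/q}$ for large $R$, while $\|g\|_q\lesssim(\log R)^{1/q}$. So \eqref{eq:Lp} fails. The case $q=1$ follows because $\cM_\beta(f,g)$ is comparable to $\cM_{\beta^{-1}}(g,f)$. The proof of Theorem~\ref{thm:Lp} is complete.

\subsection{Double recurrence}
Here constants may depend on $k_1,k_2$. Let $B_N(f,g)$ denote the average \eqref{eq:erg}, and let $B^*(f,g):=\sup_NB_N(|f|,|g|)$. We first show that for $\Lambda\ge2$ and $a,b\colon X\to[0,\Lambda]$,
\begin{equation}\label{eq:transfer}
\PP\big(B^*(a,b)>C(\log\Lambda)^5\big)\lesssim\|a\|_1+\|b\|_1 .
\end{equation}

This is Calder\'on's transference argument \cite{C}. Fix $x\in X$ and an integer $L\ge1$. Let $\tilde a$ equal $a(T^jx)$ on $[j-\frac12,j+\frac12)$ for $|j|\le(1+|k_1|+|k_2|)L$, and zero elsewhere. Define $\tilde b$ in the same way. For integers $|i|\le L$ and $N\le L$, and for $|y-i|<1/4$, we have
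\[
B_N(a,b)(T^ix)\lesssim\cM_{k_2/k_1}(\tilde a,\tilde b)(y).
\]
By Theorem~\ref{thm:end}, the number of $|i|\le L$ with $\max_{N\le L}B_N(a,b)(T^ix)>C(\log\Lambda)^5$ is $O(\|\tilde a\|_1+\|\tilde b\|_1)$. Integrating in $x$, dividing by $L$ and letting $L\to\infty$, we obtain \eqref{eq:transfer}.

Now let $f,g\in L(\log L)^6$. Write $f=\sum_{i\ge0}f_i$, where $f_0$ is the restriction of $f$ to $\{|f|\le2\}$ and $f_i$ is its restriction to $\{2^{2^{i-1}}<|f|\le2^{2^i}\}$ for $i\ge1$. Decompose $g$ in the same way. After multiplying $f$ and $g$ by constants in the estimates, we may use $\|f_i\|_1,\|g_i\|_1\lesssim2^{-6i}$, where from now on the constants also depend on $f$ and $g$.

Fix $\sigma\in(0,1)$ and put $\mu_{ij}:=\sigma(1+i+j)^{-3}$. Apply \eqref{eq:transfer} with
\[
a=\mu_{ij}2^{6i}|f_i|,\qquad b=\mu_{ij}2^{6j}|g_j|,\qquad\Lambda=2^{6n+2^n},\qquad n=\max(i,j).
\]
Outside a set of probability $O(\sum_{i,j}\mu_{ij})=O(\sigma)$, we get for all $i,j$
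\[
B^*(f_i,g_j)\lesssim\mu_{ij}^{-2}\,2^{5n-6i-6j}\le\sigma^{-2}(1+i+j)^6\,2^{-\max(i,j)} .
\]
The right-hand side is summable in $i$ and $j$. Hence, outside that set, the series $B_N(f,g)=\sum_{i,j}B_N(f_i,g_j)$ converges uniformly in $N$.

Each $f_i$ and $g_j$ is bounded, so each term converges almost everywhere as $N\to\infty$ by Bourgain's theorem \cite{B2}. Therefore $B_N(f,g)$ converges outside a set of probability $O(\sigma)$. Letting $\sigma\to0$ proves Theorem~\ref{thm:erg}.

\end{document}
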